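\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{mythm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\underline E}
\newcommand{\dr}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pont}{Pont}
\DeclareMathOperator{\gtr}{gtr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Bott's vanishing theorem for foliations of H\"older class}
\author{Claude}
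\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper considers foliations of codimension $q$ and of class $C^{1+\alpha}$, for an arbitrary exponent $0<\alpha\leq 1$. It proves that the real Pontryagin algebra of the normal bundle vanishes in all degrees greater than $\min\{2q/\alpha,\ q/\alpha+q(q+3)/2\}$. The same bound holds for every graded vector bundle with a transversally H\"older representation up to homotopy along the leaves.

As an application, Tsuboi's theorem that the classifying space of $C^1$-foliations has the homotopy type of $BO(q)$ extends to no H\"older class in codimension $q\geq 2$. For each $\alpha>0$, this yields explicit plane fields that are not homotopic to a $C^{1+\alpha}$-foliation, and vanishing theorems for flat $C^{1+\alpha}$-bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Bott found in \cite{Bott70} a topological obstruction to the integrability of plane fields: if $\nu$ is the normal bundle of a $C^2$-foliation of codimension $q$, then its real Pontryagin algebra $\Pont^\bullet(\nu)$ vanishes above degree $2q$. Haefliger \cite{Haefliger71} introduced the classifying space $B\Gamma_q^r$ for foliations of class $C^r$, together with the map
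\[ B\Gamma_q^r\longrightarrow BO(q) \]
that classifies the normal bundle. For $r\geq 2$ and $q\geq 2$, Bott's theorem gives this map a large kernel in cohomology.

Tsuboi proved in \cite{Tsuboi89} that for $r=1$ the same map is a weak homotopy equivalence. So nothing remains of Bott's obstruction in class $C^1$. The homotopy type of $B\Gamma^r_q$ for $r>1$ is recorded as an open problem in Hurder's survey \cite[\S1]{Hurder09}. For $1<r<2$, a first part of this problem is to locate the passage from Tsuboi's theorem to Bott's.

\begin{question}
Does Tsuboi's theorem persist in class $C^{1+\alpha}$ for small $\alpha>0$, or does Bott's obstruction appear for every positive H\"older exponent?
\end{question}

This paper shows that the second alternative holds in every codimension $q\geq 2$.

\subsection*{Vanishing theorems between class $C^1$ and class $C^2$}
The earlier results on characteristic classes in this range that are known to the author all need a large exponent. Hurder and Katok \cite{HuKa90} extended the Godbillon--Vey invariant in codimension one to $\alpha>1/2$, see also \cite{Tsuboi92}. To the author's recollection, they also indicate an extension of the secondary classes to codimension $q$ for $\alpha>q/(q+1)$, and no novelty is claimed for that range. Recent versions of Bott's theorem \cite{FMST26,Zhuang26} change the ground field or the complex of forms, but not the regularity.

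For $q\geq1$ and $0<\alpha\leq 1$, set
\[ n_q:=\frac{q(q+3)}{2},\qquad
N(q,\alpha):=\min\left\{\frac{2q}{\alpha},\ \frac q\alpha+n_q\right\}. \]
The main result is the following (see Theorem \ref{normal}).

\begin{mythm}\label{intro_normal}
Let $\nu$ be the normal bundle of a foliation, or more generally of a Haefliger structure, of codimension $q$ and of class $C^{1+\alpha}$. Then
\[ \Pont^l(\nu)=0\qquad\text{for all } l>N(q,\alpha). \]
\end{mythm}

For $\alpha=1$, the bound is Bott's bound $2q$. For small $\alpha$, it is $q/\alpha$ up to an additive constant.

The proof builds on Jotz Lean's treatment of Bott's theorem in \cite{Jotz19}. There, the theorem is a statement on an arbitrary graded vector bundle with a representation up to homotopy of a subalgebroid. The representation is extended to a connection up to homotopy whose curvature lies in a nilpotent ideal, and the graded traces of the powers of this curvature compute classes that do not depend on the extension. In the same spirit, Theorem \ref{intro_normal} is deduced from the following result (see Theorem \ref{main}).

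\begin{mythm}\label{intro_graded}
Let $M$ be a smooth manifold with a Haefliger structure of codimension $q$ and of class $C^{1+\alpha}$. If a graded vector bundle $\E\to M$ carries an $\alpha$-H\"older representation up to homotopy along this structure, then $\Pont^l(\E)=0$ for all $l>N(q,\alpha)$.
\end{mythm}

An extension of a H\"older representation has in general no curvature. The representation is therefore averaged over transverse ellipsoids of size $\eps$. The curvature of the average is of order $\eps^\alpha$ in a rescaled metric of volume $O(\eps^{-q})$, which gives the bound $2q/\alpha$. Up to an error of order $\eps^{2\alpha}$, it also lies in an ideal generated by $n_q$ one-forms, which gives the second bound.

Several ingredients of this argument come from elsewhere. The quadratic estimate for the average of a product is due to Constantin, E and Titi \cite{CET94}, and was applied to curvature by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS12}. Bounding characteristic numbers by curvature and volume is the principle of Gromov's $K$-area \cite{Gromov96}. The transverse rescaling is an adiabatic limit as in \cite{LiZh01}, and the use of transverse metrics as extra variables goes back to Connes \cite{Connes86}.

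\subsection*{Obstructions to integrability and to flatness}
Let $F\Gamma_q^r$ be the homotopy fibre of $B\Gamma_q^r\to BO(q)$. The answer to the question above reads as follows (see Theorem \ref{fibre}).

\begin{mythm}
Let $q\geq 2$ and $0<\alpha\leq1$. Then $F\Gamma_q^{1+\alpha}$ has non-zero reduced rational homology in some degree $j\leq N(q,\alpha)+3$. For real $r\geq 1$, the map $B\Gamma^r_q\to BO(q)$ is a weak homotopy equivalence if and only if $r=1$.
\end{mythm}

The obstruction is visible on Bott's original examples (see Theorem \ref{planes}).

\begin{mythm}
For each $q\geq 2$ and each $\alpha>0$, there is a closed manifold with a smooth plane field of codimension $q$ that is homotopic to the tangent field of a $C^1$-foliation, but not to that of a $C^{1+\alpha}$-foliation.
\end{mythm}

Likewise, Morita's vanishing theorem \cite{Morita87} for the characteristic classes of flat surface bundles has an analogue in each H\"older class (see Example \ref{surfaces}).

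\subsection*{Outline of the paper}
Section \ref{background} collects the background on Pontryagin characters and Haefliger structures, and defines H\"older representations up to homotopy. Section \ref{averaging} constructs the averaging operator and proves the estimates on it. Section \ref{Bott_sec} proves Theorems \ref{intro_normal} and \ref{intro_graded}, and Section \ref{applications} gives the applications.

\subsection*{Outlook}
This paper does not prove that the bound $N(q,\alpha)$ is optimal, and the constant $n_q$ may well be too large. Since a real line bundle has no real Pontryagin classes, the results also give no information on $B\Gamma_1^{1+\alpha}$.

\section{Preliminaries}\label{background}
This section fixes the notation and explains in which sense the normal bundle of a $C^{1+\alpha}$-foliation is a representation. A map is of class $C^{1+\alpha}$ if it is $C^1$ with locally $\alpha$-H\"older derivative. Cohomology has real coefficients unless stated otherwise.

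\subsection{Connections up to homotopy and Pontryagin characters}
Let $\E=\bigoplus_{z\in\mathbb Z}E_z[z]$ be a smooth graded vector bundle of finite rank over a smooth manifold $M$. Write
\[ \Lambda:=\wedge^\bullet T^*M\otimes\underline{\End}(\E). \]
This is a bundle of algebras, graded by the total degree. Fix a smooth connection $\nabla$ on $\E$ that preserves the grading.

A \textbf{connection up to homotopy} on $\E$ is an operator $\dr_\nabla+A$, where $A$ is a section of $\Lambda$ of total degree $1$. Its square is the multiplication by its \textbf{curvature}
\[ R_A=R_\nabla+\dr_\nabla A+A\wedge A. \]
It is a \textbf{representation up to homotopy} if $R_A=0$ \cite{ArCr12}.

The graded trace $\gtr(R_A^k)$ is a closed $2k$-form. Its class $\sigma^k(\E)\in H^{2k}(M)$ does not depend on $A$, see \cite{Quillen85} and \cite[\S4.3]{Jotz19}. The classes $\sigma^k(\E)$, $k\geq 1$, generate the \textbf{Pontryagin algebra} $\Pont^\bullet(\E)$. For an ordinary vector bundle, this is the algebra generated by the real Pontryagin classes, and that description defines it over any base space.

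Let $M$ be closed and oriented, of dimension $2k=2(k_1+\ldots+k_r)$. Then
\begin{equation}\label{numbers}
\bigl\langle\sigma^{k_1}(\E)\cdots\sigma^{k_r}(\E),[M]\bigr\rangle
=\int_M\gtr(R_A^{k_1})\wedge\ldots\wedge\gtr(R_A^{k_r}).
\end{equation}
The right-hand side is continuous in $A$ for the $C^1$-topology. Hence \eqref{numbers} also holds if $A$ is only of class $C^1$.

By Thom \cite{Thom54}, the rational homology of a space $X$ is spanned by images of fundamental classes of closed oriented smooth manifolds. So a class in $H^l(X)$ is zero if its pullback under each map from such a manifold of dimension $l$ is zero.

\subsection{Haefliger structures and their graphs}
A \textbf{Haefliger structure} of codimension $q$ and of class $C^{1+\alpha}$ on a space $X$ is given by an open cover $(U_i)$, continuous maps $f_i\colon U_i\to\R^q$, and, for $x\in U_i\cap U_j$, germs $\gamma^x_{ij}$ of $C^{1+\alpha}$-diffeomorphisms of $\R^q$ sending $f_j(x)$ to $f_i(x)$. Locally in $x$, these must be the germs of a single diffeomorphism, and they must satisfy $\gamma^x_{ia}=\gamma^x_{ij}\circ\gamma^x_{ja}$. The \textbf{normal bundle} $\nu$ has the transition matrices
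\[ J_{ij}(x):=D\gamma_{ij}^x(f_j(x)). \]
Haefliger structures pull back under continuous maps. A foliation of class $C^{1+\alpha}$ is the case where $X$ is a smooth manifold and the $f_i$ are $C^1$-submersions.

A Haefliger structure on a smooth manifold $M$ has a \textbf{graph} \cite{Haefliger71}, obtained by gluing neighbourhoods of the graphs of the maps $f_i$. This is a manifold $W$ with a map $\pi\colon W\to M$, a continuous section $s$ of $\pi$, and an atlas of charts
\[ (\pi,y_i)\colon W_i\to M\times\R^q \]
onto open subsets. Locally on $W_i\cap W_j$, the function $y_i$ is the composition of $y_j$ with a $C^{1+\alpha}$-diffeomorphism. After refining the cover, $U_i=s^{-1}(W_i)$ and $f_i=y_i\circ s$, and $\gamma_{ij}^x$ is the change from $y_j$ to $y_i$ on the fibre $W_x:=\pi^{-1}(x)$. In particular, $\gamma_{ij}^x$ is locally independent of $x$. The normal bundle is the pullback under $s$ of the vertical tangent bundle $\nu_W$ of $W$.

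The level sets of the functions $y_i$ define a foliation of $W$, and $\pi$ identifies its leaves locally with $M$. So a section of $\pi^*\Lambda$ is given in a chart by elements $u(x,y)\in\Lambda_x$, and $\dr_\nabla u$ is defined by differentiating in $x$ with $y$ fixed. This does not depend on the chart.

\subsection{H\"older representations up to homotopy}
Call a section $u$ of $\pi^*\Lambda$ \textbf{admissible} if, in each chart, $u$ and its first derivatives in $x$ exist and are continuous in $(x,y)$, and
\[ |u(x,y)-u(x,y')|\leq C|y-y'|^\alpha \]
on compact sets.

\begin{definition}
An \textbf{$\alpha$-H\"older representation up to homotopy} on $\E$, along a Haefliger structure with graph $W$, is an admissible section $A$ of $\pi^*\Lambda$ of total degree $1$ such that
\begin{equation}\label{flat}
R_\nabla+\dr_\nabla A+A\wedge A=0\quad\text{on } W.
\end{equation}
\end{definition}

That is, $\dr_\nabla+A$ is a representation up to homotopy on $\pi^*\E$ of the tangent algebroid of the leaves of $W$. No derivative of $A$ transverse to the leaves is required. The graph and $A$ pull back under smooth maps $M'\to M$.

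The next lemma replaces the Bott connection.

\begin{lemma}\label{bott_conn}
Let $M$ be a closed manifold with a Haefliger structure of class $C^{1+\alpha}$, and let $E$ be a smooth vector bundle that is isomorphic to $\nu$. After shrinking $W$ to a neighbourhood of $s(M)$, the bundle $E[0]$ carries an $\alpha$-H\"older representation.
\end{lemma}

\begin{proof}
Take a continuous isomorphism $\phi\colon E\to\nu$, and let $\phi_a\colon E|_{U_a}\to\R^q$ be its expression in the chart $a$. Choose a finite smooth partition of unity $(\rho_a)$ with supports $K_a\subseteq U_a$. Removing from $W$ the closed sets $\pi^{-1}(K_a)\setminus W_a$, assume that $\pi^{-1}(K_a)\subseteq W_a$.

Choose smooth fibrewise linear maps $\psi_a\colon E|_{U_a}\to\R^q$ close to $\phi_a$ on $K_a$. In the chart $a$, the map $\rho_a\psi_a$ defines a morphism $\pi^*E\to\nu_W$, which extends by zero to $W$. The sum $\Phi$ of these morphisms reads in the chart $i$
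\[ \Phi_i(x,y)=\sum_a\rho_a(x)\,D\gamma^x_{ia}\bigl(\gamma_{ai}^x(y)\bigr)\,\psi_a(x). \]
Along $s$, it is close to $\phi$. So $\Phi$ is invertible after shrinking $W$ again.

Locally, each summand is the product of an $\alpha$-H\"older function of $y$ with a smooth function of $x$. For fixed $y$, the operator $\Phi_i^{-1}\circ\dr\circ\Phi_i$ is a flat connection on an open part of $E$. Write it $\dr_\nabla+A$. Then $A$ is admissible and satisfies \eqref{flat}. Finally, $\Phi_i$ and $\Phi_j$ differ by the factor $D\gamma_{ij}$, which is locally constant along the leaves. Hence $A$ does not depend on $i$.
\end{proof}

\section{Averaging over the fibres of the graph}\label{averaging}
This section constructs an operator $S$ that turns admissible sections over $W$ into $C^1$-sections over $M$. It then measures the failure of $S$ to commute with products and with $\dr_\nabla$.

Throughout the section, $M$ is closed and $s$ is of class $C^1$. The latter can always be arranged. Indeed, cover $M$ by finitely many closed discs, each sent by $s$ into one chart. On a neighbourhood of each disc in turn, replace $f_i$ by $(1-\lambda)f_i+\lambda\tilde f_i$, where $\tilde f_i$ is a close smooth approximation and $\lambda$ is a cut-off function equal to $1$ near the disc. Since the chart changes are $C^1$, each step keeps $s$ of class $C^1$ where it already was.

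Fix a finite smooth partition of unity $(\rho_i)$ with supports $K_i\subseteq U_i$. By compactness, there is a $\delta>0$ such that for $x$ near $K_i\cap K_j$, the map $\gamma^x_{ij}$ is defined on the ball of radius $\delta$ around $f_j(x)$, with uniformly bounded $C^{1+\alpha}$-norm. The parameter $\eps>0$ is always small compared with $\delta$, and $C$ denotes constants that depend neither on $x$ nor on $\eps$. In sums evaluated at $x$, only the indices $i$ with $x\in K_i$ occur.

\subsection{A rescaled metric}
Choose a Riemannian metric on $M$ and a fibre metric on $\E$. Define a continuous Riemannian metric on $M$ by
\[ |v|_\eps^2:=|v|^2+\eps^{-2}\sum_i\rho_i\,|\dr f_i(v)|^2. \]
For a function or a form, the notation $O(\eps^a)$ means from now on that its pointwise norm \emph{in this metric} is at most $C\eps^a$. Since $|v|_\eps\geq|v|$, the norm of a form in the rescaled metric is at most its norm in the original one. Further, the product of a form $O(\eps^a)$ with a form $O(\eps^b)$ is $O(\eps^{a+b})$.

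\begin{lemma}\label{metric}
On $K_i$, the components of $\dr f_i$ are $O(\eps)$. The volume of $M$ in the rescaled metric satisfies $\vol_\eps(M)\leq C\eps^{-q}$.
\end{lemma}

\begin{proof}
At each point, some $\rho_j$ is at least the inverse of the number of charts. For this $j$, $|\dr f_j(v)|\leq C\eps|v|_\eps$. The equality $\dr f_i=J_{ij}\,\dr f_j$ gives the first claim. It also shows that the bounded quadratic form $\sum_i\rho_i|\dr f_i|^2$ has rank at most $q$. So the ratio of the two volume densities is at most $(1+C\eps^{-2})^{q/2}$.
\end{proof}

\subsection{A transverse metric and a nilpotent ideal}
Define on $K_i$ a positive definite matrix $h_i$ and a symmetric matrix of one-forms $\eta_i$ by
\[ h_i:=\sum_a\rho_a\,J_{ai}^TJ_{ai},\qquad
\eta_i:=\sum_a\dr\rho_a\,J_{ai}^TJ_{ai}. \]
The chain rule $J_{aj}=J_{ai}J_{ij}$ gives
\begin{equation}\label{tensor}
h_j=J_{ij}^Th_iJ_{ij},\qquad \eta_j=J_{ij}^T\eta_iJ_{ij}\qquad\text{on }K_i\cap K_j.
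\end{equation}

For $x\in K_i$, let $I_x\subseteq\wedge^\bullet T_x^*M$ be the ideal generated by the $q$ components of $\dr f_i(x)$ and the $q(q+1)/2$ distinct entries of $\eta_i(x)$. By \eqref{tensor} and $\dr f_i=J_{ij}\,\dr f_j$, it does not depend on $i$. It is generated by $n_q$ one-forms, and so
\begin{equation}\label{nilpotent}
I_x^{\,n_q+1}=0.
\end{equation}
This ideal takes the place of the ideal generated by the annihilator of the subalgebroid in \cite[\S3.1]{Jotz19}.

The matrix $h_i$ is not differentiable, and is regularised as follows. Fix a smooth radial function $\chi\geq0$ on $\R^q$ with integral $1$ and support in the unit ball. Set
\[ J^\eps_{ai}(x):=\int D\gamma_{ai}^x(y)\,\eps^{-q}\chi\Bigl(\frac{y-f_i(x)}{\eps}\Bigr)dy,
\qquad h_i^\eps:=\sum_a\rho_a\,(J^\eps_{ai})^TJ^\eps_{ai}. \]
Since $\gamma^x_{ai}$ is locally independent of $x$ and $f_i$ is $C^1$, the matrix $h_i^\eps$ is of class $C^1$ near $K_i$.

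\begin{lemma}\label{h_eps}
On $K_i$, $\ h_i^\eps=h_i+O(\eps^\alpha)$ and $\dr h_i^\eps=\eta_i+O(\eps^\alpha)$.
\end{lemma}

\begin{proof}
For $x\in K_a\cap K_i$ and $|w|\leq 1$, the matrix $\Delta(w):=D\gamma^x_{ai}(f_i(x)+\eps w)-J_{ai}(x)$ is $O(\eps^\alpha)$. Since $\int\chi=1$ and $\int\partial_b\chi=0$,
\[ J_{ai}^\eps-J_{ai}=\int\Delta\,\chi\,dw,\qquad
\dr J_{ai}^\eps=-\sum_{b=1}^q\frac{\dr f_i^b}{\eps}\int\Delta\,\partial_b\chi\,dw. \]
By Lemma \ref{metric}, both are $O(\eps^\alpha)$. The claims follow with the Leibniz rule.
\end{proof}

In particular, for small $\eps$ the matrices $h_i^\eps(x)$ stay in a compact set of positive definite matrices.

\subsection{The averaging operator}
For a positive definite matrix $h$, set $\chi_h(w):=(\det h)^{1/2}\chi(h^{1/2}w)$. This is a probability density on $\R^q$, and it is smooth in $(h,w)$. Since $\chi$ is radial,
\begin{equation}\label{covariance}
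\chi_{L^ThL}(w)=|\det L|\,\chi_h(Lw)
\end{equation}
for each invertible matrix $L$.

For $x$ near $K_i$, let $\mu_{i,x}$ be the probability measure on $W_x$ whose density in the chart $i$ is
\[ m_i(x,y):=\eps^{-q}\,\chi_{h_i^\eps(x)}\Bigl(\frac{y-f_i(x)}{\eps}\Bigr). \]
In each chart $j$ with $x\in K_j$, it is supported within distance $C\eps$ of $f_j(x)$. The shape of these measures is chosen so that they almost agree.

\begin{lemma}\label{overlap}
For $x\in K_i\cap K_j$, the total variation of $\mu_{i,x}-\mu_{j,x}$ is $O(\eps^\alpha)$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_{ij}^x$ and $J=J_{ij}(x)$, and use on $W_x$ the coordinate $w$ given by $y_j=f_j(x)+\eps w$. Both measures are supported in $\{|w|\leq C\}$. On this ball,
\[ \frac{\gamma(f_j(x)+\eps w)-f_i(x)}{\eps}=Jw+O(\eps^\alpha),\qquad
D\gamma(f_j(x)+\eps w)=J+O(\eps^\alpha). \]
By Lemma \ref{h_eps}, \eqref{covariance} and \eqref{tensor}, the density of $\mu_{i,x}$ with respect to $dw$ is therefore
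\[ |\det J|\,\chi_{h_i(x)}(Jw)+O(\eps^\alpha)=\chi_{h_j(x)}(w)+O(\eps^\alpha). \]
The density of $\mu_{j,x}$ is $\chi_{h_j^\eps(x)}(w)=\chi_{h_j(x)}(w)+O(\eps^\alpha)$ as well.
\end{proof}

Now define the \textbf{average} of a continuous section $u$ of $\pi^*\Lambda$ by
\[ (Su)(x):=\sum_i\rho_i(x)\int_{W_x}u\,d\mu_{i,x}\ \in\Lambda_x. \]
The operator $S$ preserves the degree and satisfies $S(\pi^*u)=u$ for sections $u$ of $\Lambda$. If $u$ is admissible, then differentiation under the integral shows that $Su$ is of class $C^1$.

\begin{proposition}\label{commutators}
Let $u$ and $v$ be admissible sections of $\pi^*\Lambda$. Then
\begin{enumerate}
\item $Su\wedge Sv=S(u\wedge v)+O(\eps^{2\alpha})$, and
\item $\dr_\nabla(Su)=S(\dr_\nabla u)+\theta+O(\eps^{2\alpha})$, where $\theta=O(\eps^\alpha)$ and $\theta(x)$ lies in $I_x\otimes\underline{\End}(\E)_x$ for all $x\in M$.
\end{enumerate}
\end{proposition}

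\begin{proof}
Fix $x\in M$. On the fibre $W_x$, set $\tilde u:=u-u(s(x))$ and $\tilde v:=v-v(s(x))$. Both are $O(\eps^\alpha)$ on the supports of the measures $\mu_{i,x}$. At the point $x$, the operator $S$ is the integral against a probability measure. Hence
\[ S(u\wedge v)-Su\wedge Sv=S(\tilde u\wedge\tilde v)-S\tilde u\wedge S\tilde v=O(\eps^{2\alpha}), \]
which is (1).

For (2), differentiate the $i$-th term of $Su$ in the chart $i$. This gives
\begin{equation}\label{derivative}
\dr_\nabla(Su)-S(\dr_\nabla u)
=\sum_i\dr\rho_i\wedge\int u\,d\mu_{i,x}
+\sum_i\rho_i\int\dr m_i\wedge u\,dy,
\end{equation}
where $\dr m_i$ is the differential in $x$ with $y$ fixed. Since $\sum_i\dr\rho_i=0$ and $\int\dr m_i\,dy=0$, the section $u$ can be replaced by $\tilde u$ on the right-hand side.

Choose $j$ with $x\in K_j$. Using again $\sum_i\dr\rho_i=0$, the first sum in \eqref{derivative} equals
\[ \sum_i\dr\rho_i\wedge\int\tilde u\,d(\mu_{i,x}-\mu_{j,x}). \]
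This is $O(\eps^{2\alpha})$ by Lemma \ref{overlap}.

The density $m_i$ depends on $x$ only through $f_i(x)$ and $h_i^\eps(x)$. So the chain rule yields
\[ \dr m_i=\sum_{b}g_{b}(y)\,\frac{\dr f_i^b}{\eps}+\sum_{b\leq c}g_{bc}(y)\,\dr(h_i^\eps)_{bc}. \]
Each of the functions $g_b$ and $g_{bc}$ is, up to sign, $\eps^{-q}$ times a first partial derivative of $(h,w)\mapsto\chi_h(w)$ at the point $\bigl(h_i^\eps(x),(y-f_i(x))/\eps\bigr)$. These functions have $L^1$-norm at most $C$, and are supported within distance $C\eps$ of $f_i(x)$. Their integrals against $\tilde u$ are thus $O(\eps^\alpha)$.

Let $\theta(x)$ be the second sum in \eqref{derivative}, with $\tilde u$ in place of $u$ and with $\eta_i$ in place of $\dr h_i^\eps$. By Lemma \ref{h_eps}, the last substitution changes the sum by $O(\eps^{2\alpha})$. By construction, $\theta(x)$ lies in $I_x\otimes\underline{\End}(\E)_x$. Since $\dr f_i/\eps$ and $\eta_i$ are $O(1)$, it is $O(\eps^\alpha)$.
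\end{proof}

\section{Bott's vanishing theorem in H\"older regularity}\label{Bott_sec}
This section computes Pontryagin numbers with the average of a H\"older representation, and lets $\eps$ tend to zero.

\subsection{The vanishing theorem for graded vector bundles}
Let $M$ be a smooth manifold with a Haefliger structure of codimension $q$ and of class $C^{1+\alpha}$. Let $A$ be an $\alpha$-H\"older representation up to homotopy on $\E$. The space $\Pont^l(\E)$ is zero for odd $l$, and for $l=2k>0$ it is spanned by the products
\[ \sigma^{k_1}(\E)\cdots\sigma^{k_r}(\E),\qquad k_1+\ldots+k_r=k. \]
By Thom's theorem, it is enough to evaluate such a product on smooth maps from closed oriented $2k$-manifolds. Pulling back all the data, assume that $M$ itself is closed and oriented of dimension $2k$. Arrange as in Section \ref{averaging} that $s$ is of class $C^1$.

The operator $\dr_\nabla+SA$ is a connection up to homotopy on $\E$ of class $C^1$. By Proposition \ref{commutators}, its curvature is
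\begin{align*}
R_{SA}&=R_\nabla+\dr_\nabla(SA)+SA\wedge SA\\
&=S\bigl(R_\nabla+\dr_\nabla A+A\wedge A\bigr)+\theta+O(\eps^{2\alpha}).
\end{align*}
The first term is zero by \eqref{flat}. Therefore
\[ R_{SA}=\theta+\theta',\qquad \theta=O(\eps^\alpha),\qquad \theta'=O(\eps^{2\alpha}), \]
and the form parts of $\theta(x)$ lie in $I_x$.

Insert this decomposition into the form
\[ \omega_\eps:=\gtr(R_{SA}^{k_1})\wedge\ldots\wedge\gtr(R_{SA}^{k_r}) \]
and expand it at a point $x$. Each of the $2^k$ terms has some number $a$ of factors $\theta$, and $k-a$ factors $\theta'$. If $a>n_q$, then the term vanishes by \eqref{nilpotent}. Otherwise $a\leq\min\{k,n_q\}$, and the term is $O(\eps^{(2k-a)\alpha})$. Hence
\[ \omega_\eps=O\bigl(\eps^{\alpha\max\{k,\,2k-n_q\}}\bigr). \]
With \eqref{numbers} and Lemma \ref{metric}, this yields
\begin{equation}\label{estimate}
\Bigl|\bigl\langle\sigma^{k_1}(\E)\cdots\sigma^{k_r}(\E),[M]\bigr\rangle\Bigr|
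=\Bigl|\int_M\omega_\eps\Bigr|
\leq C\,\eps^{\alpha\max\{k,\,2k-n_q\}-q}.
\end{equation}

The left-hand side does not depend on $\eps$. The exponent on the right is positive if $2k>2q/\alpha$, and also if $2k>q/\alpha+n_q$. In both cases the left-hand side is zero, and the following theorem is proved.

\begin{theorem}\label{main}
Let $M$ be a smooth manifold with a Haefliger structure of codimension $q$ and of class $C^{1+\alpha}$, where $0<\alpha\leq1$. Let $\E\to M$ be a graded vector bundle of finite rank with an $\alpha$-H\"older representation up to homotopy along this structure. Then the Pontryagin spaces
\[ \Pont^l(\E)\subseteq H^l(M) \]
are zero for all $l>N(q,\alpha)$.
\end{theorem}

\begin{remark}
The two bounds use different amounts of information. The bound $2q/\alpha$ follows from $R_{SA}=O(\eps^\alpha)$ alone. The bound $q/\alpha+n_q$ uses the ideal $I_x$, and so it needs Lemma \ref{overlap}. This is where the H\"older continuity of the derivatives of the holonomy maps is essential.
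\end{remark}

\subsection{The vanishing theorem for normal bundles}
Consider now a Haefliger structure on an arbitrary space $X$, and pull it back to a closed oriented manifold $M$. Its normal bundle there is isomorphic to a smooth vector bundle, which carries an $\alpha$-H\"older representation by Lemma \ref{bott_conn}. Theorem \ref{main} and Thom's theorem then give the main result.

\begin{theorem}\label{normal}
Let $\nu$ be the normal bundle of a Haefliger structure of codimension $q$ and of class $C^{1+\alpha}$ on a space $X$, where $0<\alpha\leq 1$. Then $\Pont^l(\nu)\subseteq H^l(X)$ is zero for all $l>N(q,\alpha)$.
\end{theorem}

The algebra $\Pont^\bullet(\nu)$ is concentrated in degrees divisible by $4$. The first such degree above $2q$ is $2q+2$ for odd $q$, and $2q+4$ for even $q$. Comparing these numbers with $2q/\alpha$ gives the following corollary.

\begin{corollary}
Assume that $\alpha>q/(q+1)$ if $q$ is odd, and that $\alpha>q/(q+2)$ if $q$ is even. Then the normal bundle of a $C^{1+\alpha}$-foliation of codimension $q$ satisfies $\Pont^l(\nu)=0$ for all $l>2q$.
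\end{corollary}

\section{Obstructions to integrability and to flatness}\label{applications}
This section applies Theorem \ref{normal} to classifying spaces, to plane fields and to flat bundles. In each case, the result is contrasted with what happens in class $C^1$.

\subsection{Application: Haefliger's classifying space}
Let $q\geq 2$, and let $l$ be the smallest multiple of $4$ with $l>N(q,\alpha)$. Then $l\leq N(q,\alpha)+4$. The space $F\Gamma_q^{1+\alpha}$ is also the homotopy fibre of the map
\[ B\Gamma_q^{1+\alpha,+}\longrightarrow BSO(q) \]
for transversally oriented structures.

The class $p_1^{l/4}\in H^l(BSO(q))$ is not zero, since it restricts on $BSO(2)$ to a power of the Euler class. By Theorem \ref{normal}, its pullback to $B\Gamma_q^{1+\alpha,+}$ is zero. The base $BSO(q)$ is simply connected. If the reduced rational homology of the fibre vanished in all degrees less than $l$, then the Serre spectral sequence would make this pullback injective on $H^l$. So it does not vanish in all these degrees.

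Further, a structure of class $C^r$ with $r>1$ is of class $C^{1+\alpha}$ for $\alpha=\min\{r-1,1\}$. Hence $B\Gamma_q^r\to BO(q)$ is not injective in cohomology for any $r>1$. The case $r=1$ is Tsuboi's theorem \cite{Tsuboi89}. Together, these facts give the following result.

\begin{theorem}\label{fibre}
Let $q\geq 2$ and $0<\alpha\leq 1$. Then
\[ \tilde H_j(F\Gamma_q^{1+\alpha};\Q)\neq0\quad\text{for some } j\leq N(q,\alpha)+3. \]
For real $r\geq1$, the map $B\Gamma_q^r\to BO(q)$ is a weak homotopy equivalence if and only if $r=1$.
\end{theorem}

\subsection{Application: plane fields}
The following plane fields are those of \cite{Bott70}, stabilised by a torus. Let $n\geq3$ be odd. A complex symplectic form on $\mathbb C^{n+1}$ defines a surjection $T\CP^n\to\mathcal O(2)$, whose kernel $H$ is the standard holomorphic contact distribution. For $q\geq2$, consider the plane field
\[ H_{n,q}:=H\oplus 0\ \subseteq\ T(\CP^n\times T^{q-2}) \]
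of real codimension $q$.

Its normal bundle is the sum of the real bundle underlying $\mathcal O(2)$ and a trivial bundle. So $p_1=4t^2$, where $t$ is the hyperplane class, and
\[ p_1^{(n-1)/2}=2^{n-1}t^{n-1}\neq 0\quad\text{in degree } 2n-2. \]
Homotopic plane fields have isomorphic normal bundles, so Theorem \ref{normal} applies to any foliation in the homotopy class of $H_{n,q}$. On the other hand, Tsuboi's theorem and Thurston's existence theorem \cite{Thurston74} show that every plane field of codimension $q\geq 2$ is homotopic to the tangent field of a $C^1$-foliation, see \cite[\S4]{Hurder09}.

\begin{theorem}\label{planes}
Let $q\geq 2$ and $0<\alpha\leq1$, and let $n$ be odd with $2n-2>N(q,\alpha)$. Then $H_{n,q}$ is homotopic to the tangent field of a $C^1$-foliation, but not to that of a $C^{1+\alpha}$-foliation.
\end{theorem}

\begin{example}
For $q=2$, the bound is $N(2,\alpha)=\min\{4/\alpha,\,2/\alpha+5\}$. The contact distribution of $\CP^5$ is not homotopic to a $C^{1+\alpha}$-foliation if $\alpha>1/2$. For odd $n\geq7$, the same holds on $\CP^n$ as soon as $\alpha>2/(2n-7)$.
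\end{example}

\subsection{Application: flat bundles}
Let $Q$ be a closed oriented smooth manifold of dimension $q$. Consider an oriented bundle with fibre $Q$ and structure group $\Diff^1_+(Q)$. For $c\in H^\bullet(BSO(q))$, let $\kappa_c$ be the fibre integral of the class $c$ of its vertical tangent bundle.

Assume that the bundle is flat with holonomy in $\Diff_+^{1+\alpha}(Q)$. Then the flat local trivialisations and the charts of $Q$ define a Haefliger structure of class $C^{1+\alpha}$ on the total space. Its normal bundle is the vertical tangent bundle, and so Theorem \ref{normal} yields the following.

\begin{corollary}\label{flat_bundles}
Let $c\in H^\bullet(BSO(q))$ be divisible by a monomial in the Pontryagin classes of degree greater than $N(q,\alpha)$. Then $\kappa_c=0$ on every flat $Q$-bundle with holonomy in $\Diff^{1+\alpha}_+(Q)$.
\end{corollary}

By Tsuboi's theorem and the Mather--Thurston theorem, the map
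\[ B\Diff_+^1(Q)^\delta\to B\Diff_+^1(Q) \]
is a homology isomorphism, see \cite{Tsuboi89} and \cite[\S1]{Nariman22}. Here $\delta$ denotes the discrete topology. So flatness in class $C^1$ forces no class $\kappa_c$ to vanish. The two examples below show that the situation is different in every H\"older class.

\begin{example}[Surface bundles]\label{surfaces}
Let $Q$ be a closed oriented surface, and let $\kappa_i$ be the fibre integral of $e^{i+1}$, where $e$ is the vertical Euler class. Since $e^2=p_1$, the class $e^{i+1}$ is divisible by a power of $p_1$ of degree at least $2i$. Hence, on flat $C^{1+\alpha}$-bundles,
\[ \kappa_i=0\qquad\text{for all }\ i>\min\Bigl\{\frac2\alpha,\ \frac1\alpha+\frac52\Bigr\}. \]
For $\alpha=1$, this is Morita's range $i\geq3$. Each $\kappa_i$ is non-zero on the mapping class group in sufficiently large genus \cite{Miller86,Morita87}.
\end{example}

\begin{example}[Sphere bundles]
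Let $q\geq 2$ be even, and consider the sphere bundle of the universal vector bundle over $BSO(q+1)$. Its vertical tangent bundle is stably the pullback of that vector bundle, and the fibre integral of $e$ is $2$. So $\kappa_{e\,p_1^j}=2p_1^j\neq0$ for all $j$. By Corollary \ref{flat_bundles}, the map
\[ H^{4j}\bigl(B\Diff^1_+(S^q)\bigr)\to H^{4j}\bigl(B\Diff_+^{1+\alpha}(S^q)^\delta\bigr) \]
fails to be injective whenever $4j>N(q,\alpha)$.
\end{example}

\end{document}
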